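\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,bm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{subsection}
\renewcommand{\vec}[1]{\bm{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\vec{F}}
\newcommand{\G}{\vec{G}}
\newcommand{\x}{\vec{x}}
\newcommand{\y}{\vec{y}}
\newcommand{\h}{\vec{h}}
\newcommand{\uu}{\vec{u}}
\newcommand{\va}{\vec{a}}
\newcommand{\vb}{\vec{b}}
\newcommand{\vc}{\vec{c}}
\newcommand{\vr}{\vec{r}}
\newcommand{\vm}{\vec{m}}
\newcommand{\al}{\vec{\alpha}}
\newcommand{\be}{\vec{\beta}}
\newcommand{\ga}{\vec{\gamma}}
\newcommand{\te}{\vec{\theta}}
\newcommand{\la}{\vec{\lambda}}
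\newcommand{\ta}{\vec{\tau}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Systems of forms of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the integral zeros of $R\geq 2$ forms of a common degree $d$ in $n$ variables. For fixed $R$ and large $d$, we prove the Hardy--Littlewood asymptotic formula and the Hasse principle for every smooth complete intersection with $n\geq(\frac14+o(1))(R-1)d2^d$. Earlier work needed $n>d2^dR+R$ for systems in general position, and roughly $d2^{d-1}R(R+1)$ variables for arbitrary smooth systems.
\end{abstract}

\section{Introduction}

\subsection{Results}

Throughout, $\F=(F_1,\dotsc,F_R)^T$ is a system of $R$ forms of degree $d$ in $n$ variables with integer coefficients, and $V(\F)\subset\mathbb{P}^{n-1}$ is its zero locus. Let $W\subset\mathbb{P}^{n-1}$ be the locus where the Jacobian matrix of $\F$ has rank less than $R$, with the convention $\dim\emptyset=-1$. A zero of $\F$ is \emph{nonsingular} if this matrix has rank $R$ there. The theorem below is deduced from three propositions in \S\ref{sec:props}.

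\begin{theorem}\label{thm:main}
Let $R\geq2$ and $\eta>0$, and let $d$ be sufficiently large in terms of $R$ and $\eta$. For a box $\cB\subset[-1,1]^n$ with sides parallel to the axes, put
\[
N_{\F,\cB}(P)=\#\{\x\in\Z^n:\x/P\in\cB,\ \F(\x)=\vec0\}.
\]
If
\begin{equation}\label{eq:main}
n-1-\dim W\geq\bigl(\tfrac14+\eta\bigr)(R-1)\,d2^d,
\end{equation}
then for $P\geq1$ we have
\[
N_{\F,\cB}(P)=\mathfrak{I}_{\F,\cB}\mathfrak{S}_{\F}P^{n-dR}+O_{\F}(P^{n-dR-1/d}).
\]
The singular integral $\mathfrak{I}_{\F,\cB}$ and the singular series $\mathfrak{S}_{\F}$ converge absolutely. The first is positive if $\F$ has a nonsingular real zero in the interior of $\cB$. The second is positive if $\F$ has a nonsingular zero over every $\Q_p$.
\end{theorem}

When $V(\F)$ is smooth of dimension $n-1-R$ one has $1+\dim W\leq R-1$, see \cite[Lemma~1.1]{RM2}. So for large $d$ every such variety satisfies the Hasse principle once
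\[
n\geq\bigl(\tfrac14+\eta\bigr)(R-1)d2^d+R-1.
\]

We compare this with earlier work. Birch \cite{Birch} obtained the asymptotic formula under the condition
\[
n-1-\dim W>(d-1)2^{d-1}R(R+1).
\]
Dietmann \cite{Dietmann} and Schindler \cite{Schindler} replaced $W$ by the singular loci of the forms in the rational pencil. Rydin Myerson made the number of variables linear in $R$ for smooth complete intersections of degree $2$ or $3$ in \cite{RM2,RM3}; see Kim and Yeon \cite{KY} for recent work on $d=2$. For $d\geq4$ the best result of this kind is the main theorem of Rydin Myerson \cite{RM}. It requires
\begin{equation}\label{eq:RM}
n>d2^dR+R,
\end{equation}
and applies only to systems in a certain Zariski open set.

For large $d$, Theorem~\ref{thm:main} dispenses with the open set and divides the number of variables in \eqref{eq:RM} by almost $4R/(R-1)$. For instance, a smooth intersection of two hypersurfaces needs about $3d2^d$ variables in Birch's theorem, about $2d2^d$ in \eqref{eq:RM} if it is in general position, and about $\frac14d2^d$ in \eqref{eq:main}. It is observed after Theorem~1.3 of \cite{RM2} that the approach through an auxiliary inequality cannot go below $d2^dR$. Even the full Weyl saving $P^{-n/2^{d-1}}$, applied on all the minor arcs, would require $n>d2^{d-1}R$.

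More is known when $R=1$. Following work of Browning and Prendiville \cite{BP}, Diao and Wurzinger \cite{DW} recently proved the smooth Hasse principle for one form with $n-1-\dim W\geq2^{d+1}-3$. We have not been able to remove the factor $d$ when $R\geq2$. Our method is weakest at frequencies such as $(a/p,\alpha_2,\dotsc,\alpha_R)$, with $p$ a prime near $P^2$ and the $\alpha_i$ arbitrary. We also obtain nothing new when $d$ is fixed and $R$ is large.

\subsection{The differenced sums}\label{sec:props}

We use van der Corput differencing in which the $i$th shift is a multiple of an integer $m_i$. This is the dilated differencing of Diao and Wurzinger \cite[\S2]{DW}, which develops the $q$-analogue of van der Corput's method used by Heath-Brown \cite{HB} and Marmon \cite{Marmon}. We choose the multipliers $m_i$ in three different ways, giving the three propositions below.

From now on $R\geq2$, the degree $d$ is large in terms of $R$, and
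\[
\rho=n-1-\dim W\geq d2^{d-2}.
\]
Implied constants may depend on $\F$ and on an arbitrarily small $\epsilon>0$, and $P$ is large in terms of $\F$. We put
\begin{gather*}
Y=P^{1/d},\qquad T=P/Y,\qquad j=\lceil(\log d)^2\rceil,\qquad L=\lceil d^{1/3}\rceil,\\
K=\lfloor d-d^{1/2}\rfloor,\qquad \kappa=(1-2/j)2^{1-d}\rho.
\end{gather*}
As $d$ is large, $L$ exceeds any given polynomial in $j$ depending only on $R$, and
\begin{equation}\label{eq:sizes}
2^j\geq2d^5,\qquad K+2L+2\leq d-j(L+1),\qquad \kappa\geq d/3\geq R+2.
\end{equation}
We write $|\cdot|$ for the supremum norm, $\|\cdot\|$ for the distance to the nearest integer vector, $\T=\R/\Z$ and $e(t)=e^{2\pi it}$. Boxes have sides parallel to the axes. The symbols $\E$ and $\Pr$ refer to the uniform distribution on the integer points of the range indicated.

\begin{definition}
Let $S(\al)=\sum_{\x\in P\cB\cap\Z^n}e(\al\cdot\F(\x))$. For a real polynomial $f$ let $\Delta_{\h}f(\x)=f(\x+\h)-f(\x)$ and
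\[
\cS(f)=\sup_B P^{-n}\Bigl|\sum_{\x\in B\cap\Z^n}e(f(\x))\Bigr|,
\]
the supremum being over boxes $B\subset[-P,P]^n$. A \emph{multiplier} is a positive integer not exceeding $T$. Given $k\geq0$ multipliers $m_1,\dotsc,m_k$, we set
\[
D(\al;m_1,\dotsc,m_k)=\Bigl(\E_{|\h_1|,\dotsc,|\h_k|\leq Y}\,\cS\bigl(\Delta_{m_1\h_1}\dotsm\Delta_{m_k\h_k}\al\cdot\F\bigr)\Bigr)^{1/2^k}.
\]
The major arcs $\fM$ consist of those $\al\in\T^R$ with $\|q\al\|\leq Y^3P^{-d}$ for some positive integer $q\leq Y^3$.
\end{definition}

For most $\al$ the multipliers can be chosen so that $m_1\dotsm m_k\al$ is very close to an integer vector, and the differencing can then stop early. This gives the next result, proved in \S\ref{sec:generic}. It accounts for the factor $R-1$ in \eqref{eq:main}.

\begin{proposition}\label{prop:generic}
Let $\mathfrak{E}$ be the set of $\al\in\T^R$ such that $\|\vr\cdot\al\|\leq P^{L-d}$ for some $\vr\in\Z^R$ with $0<|\vr|\leq P^L$. If $\al\notin\mathfrak{E}$ then $S(\al)\ll P^{n-d\kappa}$.
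\end{proposition}

In \S\ref{sec:pointwise} we show that a few multipliers are enough to recover almost the full Weyl saving.

\begin{proposition}\label{prop:pointwise}
\textup{(i)} Let $0\leq i\leq K$, let $q_1,\dotsc,q_i$ be multipliers with product $Q$, and let $\al\in\T^R$. Then either $D(\al;q_1,\dotsc,q_i)\ll P^{-\kappa}$, or there is a positive integer $m\leq P^L$ with
\begin{equation}\label{eq:exceptional}
\|mQ\al\|\leq P^{3L+i-d}.
\end{equation}
\textup{(ii)} If $\al\notin\fM$ then $S(\al)\ll P^{n-\kappa}$.
\end{proposition}

The first $K$ multipliers are thus still at our disposal. In \S\ref{sec:coset} we use them to obtain square-root cancellation between different values of $\al$.

\begin{proposition}\label{prop:coset}
Let $0\leq i\leq K$ and let $q_1,\dotsc,q_i$ be distinct primes in $(T/2,T]$ with product $Q$. Let $\Lambda$ be the intersection of $\Z^R$ with an $r$-dimensional subspace of $\Q^R$. Uniformly in $\Lambda$ and $\al$ we have
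\[
\E_{\la\in\Lambda/Q\Lambda}\,S(\al+\la/Q)\ll P^nQ^{-r/2}D(\al;q_1,\dotsc,q_i).
\]
\end{proposition}

Granting these results, we can prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $N_{\F,\cB}(P)=\int_{\T^R}S(\al)\,d\al$.

\emph{The major arcs.} For $\va/q$ in lowest terms let
\[
S_q(\va)=\E_{\x\bmod q}\,e(\va\cdot\F(\x)/q),\qquad I(\ga)=\int_{\cB}e(\ga\cdot\F(\x))\,d\x.
\]
Splitting into residue classes gives, for $q\leq P$, the usual approximation
\begin{equation}\label{eq:approx}
P^{-n}S(\va/q+P^{-d}\ga)=S_q(\va)I(\ga)+O\bigl(q(1+|\ga|)/P\bigr).
\end{equation}
If $q$ is large and $P=q$, then $\va/q\notin\fM$. So Proposition~\ref{prop:pointwise}(ii), for the box $(0,1]^n$, gives $S_q(\va)\ll q^{-R-2}$. If $|\ga|$ is large and $P=|\ga|^{d/4}$, then $P^{-d}\ga\notin\fM$. So the same result and \eqref{eq:approx} give $I(\ga)\ll P^{-\kappa}+|\ga|/P\ll|\ga|^{-R-2}$. Hence
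\[
\mathfrak{S}_{\F}=\sum_{q\geq1}\ \sum_{\substack{\va\bmod q\\(\va,q)=1}}S_q(\va),\qquad\mathfrak{I}_{\F,\cB}=\int_{\R^R}I(\ga)\,d\ga
\]
converge absolutely, and the range $q\max(1,|\ga|)>Y^3$ contributes $O(Y^{-3/2})$ to their product. The set $\fM$ is the disjoint union of the arcs on which $q\max(1,|\ga|)\leq Y^3$, and it has measure $O(Y^{3R+3}P^{-dR})$. Therefore
\[
\int_{\fM}S(\al)\,d\al=P^{n-dR}\bigl(\mathfrak{I}_{\F,\cB}\mathfrak{S}_{\F}+O(Y^{-3/2}+Y^{3R+6}/P)\bigr),
\]
and the error is acceptable.

Positivity follows in the standard way. The series $\mathfrak{S}_{\F}$ is an absolutely convergent product of $p$-adic densities, which are positive by Hensel's lemma when nonsingular zeros exist. Since $I$ is integrable, the image under $\F$ of Lebesgue measure on $\cB$ has a continuous density, whose value at $\vec0$ is $\mathfrak{I}_{\F,\cB}$. Given a nonsingular interior zero, this is positive by the implicit function theorem.

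\emph{Decomposing $\mathfrak{E}$.} Let $\mathcal{R}=\{\vr\in\Z^R:0<|\vr|\leq P^L\}$, and let $1_{\vr}$ be the indicator function of the condition $\|\vr\cdot\al\|\leq P^{L-d}$. Suppose that $\vr_1,\dotsc,\vr_w\in\mathcal{R}$ are linearly independent. Call a measurable function $c:\T^R\to\{0,\pm1\}$ \emph{adapted} to them if it vanishes wherever $1_{\vr_1}\dotsm1_{\vr_w}$ does, and is invariant under translation by real vectors orthogonal to all the $\vr_l$. We claim that $1_{\mathfrak{E}}$ is a sum of $O(P^{LR^2})$ adapted functions, each with $w\geq1$.

Order $\mathcal{R}$ arbitrarily. For $\mathcal{A}\subset\mathcal{R}$ let $\Pi(\mathcal{A})=\prod_{\vr\in\mathcal{A}}(1-1_{\vr})$, so that
\begin{equation}\label{eq:sieve}
\Pi(\mathcal{A})=1-\sum_{\vr\in\mathcal{A}}1_{\vr}\,\Pi(\{\vr'\in\mathcal{A}:\vr'<\vr\}).
\end{equation}
This expresses $1_{\mathfrak{E}}=1-\Pi(\mathcal{R})$ as a sum of terms $c\,\Pi(\mathcal{A})$ with $c$ adapted to one vector. Given such a term with $c$ adapted to $\vr_1,\dotsc,\vr_w$, absorb into $c$ the factors $1-1_{\vr}$ for which $\vr$ lies in their span, and apply \eqref{eq:sieve} to the remaining product. We obtain one adapted function, and further terms of the same shape with one more independent vector. The process stops after $R$ rounds. It produces at most one function for each sequence $\vr_1,\dotsc,\vr_w$, which proves the claim.

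\emph{The minor arcs.} Fix distinct primes $q_1,\dotsc,q_K\in(T/2,T]$ and put $Q_i=q_1\dotsm q_i$, so that $Q_i\gg P^{i-1}$. For $0\leq i\leq K$, let $\fN_i$ be the set of $\al$ satisfying \eqref{eq:exceptional} with $Q=Q_i$ for some positive $m\leq P^L$. Let $\fN_{K+1}=\T^R$. Then
\[
\fM\subset\fN_0\subset\fN_1\subset\dotsb\subset\fN_{K+1}.
\]
The set $\fN_0$ has measure $O(P^{(3R+1)L-dR})$. By Propositions~\ref{prop:generic} and~\ref{prop:pointwise}(ii), the integral of $|S|$ over $(\T^R\setminus\mathfrak{E})\cup(\fN_0\setminus\fM)$ is $O(P^{n-dR-1})$. It remains to integrate $1_{\mathfrak{E}}S$ over the sets $\fN_{i+1}\setminus\fN_i$.

Let $c$ be adapted to $\vr_1,\dotsc,\vr_w$, and let $\Lambda$ be the lattice of integer vectors orthogonal to these. Both $c$ and $\fN_{i+1}\setminus\fN_i$ are invariant under translation by $Q_i^{-1}\Lambda$. By Propositions~\ref{prop:coset} and~\ref{prop:pointwise}(i),
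\begin{align*}
\int_{\fN_{i+1}\setminus\fN_i}c(\al)S(\al)\,d\al
&=\int_{\fN_{i+1}\setminus\fN_i}c(\al)\,\E_{\la\in\Lambda/Q_i\Lambda}S(\al+\la/Q_i)\,d\al\\
&\ll P^{n-\kappa}Q_i^{-(R-w)/2}\int_{\fN_{i+1}}|c(\al)|\,d\al.
\end{align*}
Extend $\vr_1,\dotsc,\vr_w$ by standard basis vectors to a basis $\vr_1,\dotsc,\vr_R$ of $\Q^R$. The map $\al\mapsto(\vr_l\cdot\al)_{l\leq R}$ is a surjective endomorphism of $\T^R$, so it preserves measure. On $\fN_{i+1}$ each coordinate of $\al$ is confined to a set of measure $O(P^{i-d+2\sqrt d})$. This follows from \eqref{eq:exceptional} if $i<K$, and is trivial if $i=K$. Hence
\[
\int_{\fN_{i+1}}|c(\al)|\,d\al\ll P^{w(L-d)+(R-w)(i-d+2\sqrt d)}.
\]
Summing over $c$ and $i$, and using $w\geq1$ and $i\leq d$, we find that
\[
\int_{\T^R\setminus\fN_0}1_{\mathfrak{E}}(\al)S(\al)\,d\al\ll P^{n-dR+(R-1)d/2+C_R\sqrt d-\kappa},
\]
where $C_R$ depends only on $R$. For large $d$, \eqref{eq:main} gives $\kappa\geq(\frac12+\eta)(R-1)d$, and the last bound is $O(P^{n-dR-1})$.
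\end{proof}

\section{Bounding the differenced sums}

In this section we estimate $D(\al;m_1,\dotsc,m_k)$ when $m_1\dotsm m_k\al$ has a good rational approximation. The outcomes are Lemmas~\ref{lem:small} and~\ref{lem:rough}.

\subsection{Differencing}

We need van der Corput's inequality with a periodic weight.

\begin{lemma}\label{lem:vdc}
Let $m$ be a multiplier, let $\chi:\Z^n\to\{0,1\}$ be periodic modulo $m$ with mean $\pi$, and let $\phi:\Z^n\to\mathbb{C}$ be supported in $[-P,P]^n$. Then
\[
\Bigl|P^{-n}\sum_{\x}\chi(\x)\phi(\x)\Bigr|^2\ll\pi\,\E_{|\h|\leq Y}\Bigl|P^{-n}\sum_{\x}\phi(\x+m\h)\overline{\phi(\x)}\Bigr|.
\]
\end{lemma}

\begin{proof}
The sum on the left equals $\sum_{|\x|\leq2P}\chi(\x)\,\E_{\y\in[0,Y]^n}\phi(\x+m\y)$. Apply Cauchy's inequality in $\x$ and expand the square.
\end{proof}

Taking $\chi=1$, we see that for any multipliers
\begin{equation}\label{eq:monotone}
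P^{-n}|S(\al)|\ll D(\al;m_1,\dotsc,m_k)\ll D(\al;m_1,\dotsc,m_k,m_{k+1})\qquad(k<d).
\end{equation}
Write $\h=(\h_1,\dotsc,\h_k)$, and $\partial_I=\prod_{i\in I}(\h_i\cdot\nabla)$ for $I\subset\{1,\dotsc,k\}$. The gradient is always taken in $\x$, and $\E_{\h}$, $\Pr_{\h}$ refer to the range $|\h|\leq Y$. Put
\[
\G_{\ta}(\x;\h)=(\tau_1\dotsm\tau_k)^{-1}\Delta_{\tau_1\h_1}\dotsm\Delta_{\tau_k\h_k}\F(\x).
\]
This is a system of polynomials in $\x,\h,\ta$ with integer coefficients, homogeneous of degree $d$ in $(\x,\h)$. Its degree in $\x$ is at most $d-k$, and its part of degree $d-k$ in $\x$ is $\partial_{\{1,\dotsc,k\}}\F$. With $\vm=(m_1,\dotsc,m_k)$ we have
\begin{equation}\label{eq:scaling}
\G_{\vm}(P\x;Y\h)=P^dT^{-k}\G_{\vm/T}(\x;\h).
\end{equation}
In Lemmas~\ref{lem:small} and~\ref{lem:rough} we shall assume that
\begin{equation}\label{eq:rational}
m_1\dotsm m_k\al\equiv\va/q+\te\pmod{\Z^R},\qquad(\va,q)=1,
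\end{equation}
where $\te\in\R^R$. In that case
\begin{equation}\label{eq:D}
D(\al;\vm)^{2^k}=\E_{\h}\,\cS(f_{\h}),\qquad f_{\h}(\x)=(\va/q+\te)\cdot\G_{\vm}(\x;\h).
\end{equation}

\subsection{Ranks modulo a prime}

Call a prime $p$ \emph{good} if $p>d$ and the locus in $\overline{\mathbb{F}}_p^n$ where the Jacobian matrix of $\F$ has rank less than $R$ has dimension at most $n-\rho$. All but finitely many primes are good. For a form $H$ over $\mathbb{F}_p$, let $\rk_pH$ be the codimension of $\{\nabla H=\vec0\}$ in $\overline{\mathbb{F}}_p^n$. We use three known facts.

First, if a cone meets a linear subspace $U$ in codimension at least $s$ within $U$, then the cone has codimension at least $s$. This is the affine dimension theorem, as every component contains the origin.

Second, a variety over $\mathbb{F}_p$ of codimension $s$, defined by $O(1)$ equations of degree $O(1)$, contains a proportion $O(\min(p,Z)^{-s})$ of the integer points with norm at most $Z$; see \cite[\S3]{BHB}.

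Third, let $f$ be a polynomial over $\mathbb{F}_p$ of degree at most $g$, where $2\leq g\leq d<p$, and let $H$ be its degree $g$ part. Katz's extension \cite[Theorem~4]{Katz} of Deligne's estimate gives
\begin{equation}\label{eq:katz}
\E_{\x\bmod p}\,e(f(\x)/p)\ll p^{-(\rk_pH)/2}.
\end{equation}

The next lemma is a variant of \cite[Lemma~1]{BHB}, proved by Birch's device of intersecting with a diagonal.

\begin{lemma}\label{lem:rank}
Let $p$ be good and $0\leq l\leq k\leq d-2$. Let
\[
H_{\h}=\sum_{I\subset\{1,\dotsc,k\},\ |I|=l}\partial_I(\vb_I\cdot\F),
\]
where the $\vb_I\in\mathbb{F}_p^R$ are not all zero. Then for $s\geq0$ we have
\[
\Pr\nolimits_{\h}(\rk_pH_{\h}\leq\rho-s)\ll\min(p,Y)^{-s},\qquad
\E_{\h}\,p^{-(\rk_pH_{\h})/2}\ll\min(p,Y)^{-\rho/4}.
\]
\end{lemma}

\begin{proof}
The equations $\nabla H_{\h}(\x)=\vec0$ define a cone in the variables $(\x,\h)$. Choose $I$ with $\vb_I\neq\vec0$, and restrict to the subspace on which $\h_i=\x$ for $i\in I$ and $\h_i=\vec0$ otherwise. By Euler's identity the equations become $\nabla(\vb_I\cdot\F)(\x)=\vec0$. So the cone has codimension at least $\rho$. The set of $\h$ whose fibre has codimension at most $\rho-s$ therefore has codimension at least $s$. Since the fibres are cones, elimination theory shows that this set is closed and is defined by $O(1)$ equations of degree $O(1)$. This gives the first bound. The second follows on taking $s=\rho/2$.
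\end{proof}

\subsection{Sets on which the gradient is small}

For a place $v$ of $\Q$, let $\Omega_v=\Z_p$ if $v=p$ and $\Omega_v=[-3,3]$ if $v=\infty$. Let $\mu$ denote the uniform probability measure on any power of $\Omega_v$. In this subsection sizes are measured by $|\cdot|_v$, and implied constants are independent of $v$.

Choose an integer $n\times\rho$ matrix $U$ of rank $\rho$ whose complex image meets the cone over $W$ only at the origin. Put $\vec\Phi_{\be}(\uu)=(\nabla(\be\cdot\F))(U\uu)$. For every complex $\be\neq\vec0$, these are $n$ forms of degree $d-1$ in $\rho$ variables with no nontrivial common zero.

The next lemma is a weak but uniform analogue of the lower bounds for log canonical thresholds in \cite{dFEM}. Its second step follows the usual proof of the Sauer--Shelah lemma.

\begin{lemma}\label{lem:sublevel}
Let $\vec\Psi$ be an $n$-tuple of polynomials over $\Q_v$ in $\rho$ variables, of degree at most $d-1$ and with coefficients $O(1)$. Suppose that its degree $d-1$ part is $\vec\Phi_{\be}$, where $|\be|_v\asymp1$. Then for $\delta>0$ the set $A=\{\uu\in\Omega_v^\rho:|\vec\Psi(\uu)|_v\leq\delta\}$ satisfies $\mu(A)\ll\delta^{\rho/(128d^2)}$.
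\end{lemma}

\begin{proof}
Put $N=64d^2$ and $\lambda=C\delta^{1/N}$, where $C$ is a large constant. We may assume that $\lambda\leq1$.

\emph{Step 1.} By Macaulay's theorem \cite{Macaulay}, forms of degree $d-1$ in $\rho$ variables with no nontrivial common zero generate an ideal containing all forms of degree greater than $\rho(d-2)$. So the linear map $\vec B\mapsto\vec B\cdot\vec\Phi_{\be}$, from $n$-tuples of forms of degree $\rho d-d+1$ to forms of degree $\rho d$, is onto for every complex $\be\neq\vec0$. Its maximal minors are integral forms in $\be$. By the Nullstellensatz, the ideal they generate in $\Z[\be]$ contains a nonzero integer multiple of a power of each $\beta_i$. So one minor is $\gg1$ when $|\be|_v\asymp1$. By Cramer's rule, every monomial of degree $E\geq\rho d$ equals $\vec B\cdot\vec\Phi_{\be}$, where $\vec B$ consists of forms of degree $E-d+1$ with coefficients $O(1)$. This differs from $\vec B\cdot\vec\Psi$ by terms of degree less than $E$.

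By induction on the degree, any polynomial with degree and coefficients $O(1)$ is a linear combination of $O(1)$ products $\uu^{\vb}\vec\Psi^{\vc}$ with $\sum b_i<\rho d$, the coefficients being $O(1)$. The products with $\sum c_i\geq\rho$ are $O(\delta^\rho)$ on $A$. So on $A$ the polynomial is within $O(\delta^\rho)$ of an element of the space $\mathcal{V}$ of polynomials of degree at most $2\rho d$. Note that
\[
\dim\mathcal{V}=\binom{2\rho d+\rho}{\rho}<(8d)^\rho=N^{\rho/2}.
\]

\emph{Step 2.} For a set $I$ of indices we define an \emph{$I$-tree} recursively. If $I$ is empty it is a single point. Otherwise, with $i=\min I$, it is a union of $N$ different $(I\setminus\{i\})$-trees, on each of which $u_i$ is constant, these $N$ constants being more than $\lambda$ apart from each other.

We claim that if $0\leq t\leq s+1$, and a compact set in $\Omega_v^s$ contains no $I$-tree with $|I|=t$, then its measure is $O_{s,N}(\lambda^{s-t+1})$. This is trivial if $t=0$ or $t=s+1$. In the other cases we use induction on $s$, slicing according to the value of $u_1$. Every slice has measure $O(\lambda^{s-t})$. A slice containing no $I'$-tree with $|I'|=t-1$ has measure $O(\lambda^{s-t+1})$. For each such $I'$, the values of $u_1$ whose slice does contain an $I'$-tree are covered by $N-1$ balls of radius $\lambda$, since otherwise there would be a $(\{1\}\cup I')$-tree. The claim follows.

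\emph{Step 3.} Let $t=\lceil\rho/2\rceil$, and suppose that $A$ contains an $I$-tree with $|I|=t$. For a point $\vec z$ of the tree put
\[
\ell_{\vec z}(\uu)=\prod_{i\in I}\prod_c\frac{u_i-c}{z_i-c},
\]
where $c$ runs over the $N-1$ constants other than $z_i$ at the branching with index $i$ on the way to $\vec z$. Then $\ell_{\vec z}$ is $1$ at $\vec z$ and $0$ at the other points of the tree, and its coefficients are $O(\lambda^{-N\rho})$. By Step 1, some element of $\mathcal{V}$ agrees with $\ell_{\vec z}$ on the tree up to $O(\lambda^{-N\rho}\delta^\rho)=O(C^{-N\rho})$. If $C$ is large, these $N^t$ elements of $\mathcal{V}$ are linearly independent, which is impossible. So Step 2 gives $\mu(A)\ll\lambda^{\rho/2}\ll\delta^{\rho/(2N)}$.
\end{proof}

\begin{lemma}\label{lem:gradient}
Let $k\leq d-1$, $|\ta|_v\leq1$, $|\be|_v=1$ and $\vc\in\Q_v^n$. For $\delta>0$ we have
\[
\mu\bigl\{(\x,\h)\in\Omega_v^{(k+1)n}:|\nabla(\be\cdot\G_{\ta})(\x;\h)-\vc|_v\leq\delta\bigr\}\ll\delta^{\rho/(128d^2)}.
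\]
\end{lemma}

\begin{proof}
We may assume that $\delta\leq1$ and $\vc=O(1)$. For scalars $t_1,\dotsc,t_k$ put $\iota(\uu)=(U\uu;t_1U\uu,\dotsc,t_kU\uu)$. By homogeneity
\[
\nabla(\be\cdot\G_{\ta})(\iota(\uu))=\omega(\vec t)\vec\Phi_{\be}(\uu),
\]
where $\omega(\vec t)$ is the value at $z=1$ of $(\tau_1\dotsm\tau_k)^{-1}\Delta_{\tau_1t_1}\dotsm\Delta_{\tau_kt_k}z^{d-1}$. This is a polynomial in $\vec t$ of degree less than $d$ with coefficients in $\Z[\ta]$, and the coefficient of $t_1\dotsm t_k$ is $(d-1)!/(d-1-k)!$. By interpolation we can fix $\vec t\in\{1,\dotsc,d\}^k$ with $|\omega(\vec t)|_v\asymp1$. For every bounded $\vec z$, Lemma~\ref{lem:sublevel} then applies to $\vec\Psi(\uu)=\nabla(\be\cdot\G_{\ta})(\vec z+\iota(\uu))-\vc$. Integrate over $\vec z$, which runs over $\Z_p^{(k+1)n}$ if $v=p$ and over a sufficiently large fixed box if $v=\infty$. The result follows by Fubini's theorem.
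\end{proof}

\subsection{Small denominators}

When the denominator in \eqref{eq:rational} is small we can stop differencing before the phase becomes linear.

\begin{lemma}\label{lem:small}
Let $m_1,\dotsc,m_k$ be multipliers with $k\leq d-j$, assume \eqref{eq:rational}, and put $\Theta=|\te|P^dT^{-k}$. Then $D(\al;\vm)\ll P^{-d\kappa}$ in each of the following cases:
\begin{enumerate}
\item[\textup{(a)}] $q=1$, $\Theta\geq Y^{1/2}$ and $|\te|\leq P^{-j}$;
\item[\textup{(b)}] $\Theta\leq1$, and $q=s^2$ for an integer $s\in[Y^{1/2},Y]$;
\item[\textup{(c)}] $\Theta\leq1$, and $q$ is either a prime in $[Y^{1/2},T]$ or a squarefree integer in $[Y^{1/2},Y]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), appending a multiplier equal to $1$ divides $\Theta$ by $T=P/Y$, and we have $\Theta\leq P$ by the time that $k=d-j$. By \eqref{eq:monotone} we may therefore assume that $Y^{1/2}\leq\Theta\leq P$ in this case. We show in all three cases that
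\begin{equation}\label{eq:goal}
\E_{\h}\,\cS(f_{\h})\ll P^\epsilon Y^{-\rho/(512d^2)}.
\end{equation}
The right side is $O(P^{-\rho/d^4})$, so the lemma will follow from \eqref{eq:D} and \eqref{eq:sizes}.

In case (a) put $s=1$, $M=\lfloor P\Theta^{-1/2}\rfloor$ and $\vec\xi=\nabla f_{\h}(\x)$. In case (b) put $M=s$ and $\vec\xi=s^{-1}\nabla(\va\cdot\G_{\vm})(\x;\h)$. In both cases $sM\leq P$. For integral $\x,\y$ with $|\x|\leq2P$, Taylor's formula and \eqref{eq:scaling} give
\[
f_{\h}(\x+s\y)\equiv f_{\h}(\x)+\vec\xi\cdot\y+\psi_{\x,\h}(\y/M)\pmod1,
\]
where $\psi_{\x,\h}$ is a polynomial of degree at most $d$ with coefficients $O(1)$. Average the sum defining $\cS(f_{\h})$ over the shifts $s\y$ with $\y\in[1,M]^n$, and remove $\psi_{\x,\h}$ by partial summation. We obtain
\begin{align*}
\E_{\h}\,\cS(f_{\h})&\ll\E_{\h}\,\E_{|\x|\leq2P}\prod_{l=1}^n\min\Bigl(1,\frac1{M\|\xi_l\|}\Bigr)\\
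&\ll(\log P)^n\sup_{\vc\in\R^n}\Pr\nolimits_{\x,\h}\bigl(\|\vec\xi-\vc\|\leq1/M\bigr),
\end{align*}
where the last step divides $\T^n$ into cubes of side $1/M$.

In case (a), with $\be=\te/|\te|$, we have
\[
\vec\xi=(\Theta/P)\,\nabla(\be\cdot\G_{\vm/T})(\x/P;\h/Y)\ll1.
\]
So the event above confines $\nabla(\be\cdot\G_{\vm/T})(\x/P;\h/Y)$ to $O(1)$ cubes of side $O(\Theta^{-1/2})$. Moving $\x$ and $\h$ by at most $1$ changes this vector by $O(1/Y)$. We may thus bound the probability by a volume, and Lemma~\ref{lem:gradient} with $v=\infty$ and $\delta\asymp Y^{-1/4}$ gives \eqref{eq:goal}.

In case (b) the event confines $\nabla(\va\cdot\G_{\vm})(\x;\h)$ to $O(1)$ residue classes modulo $s$. As $s\leq Y$, we lose only a constant factor on taking $\x,\h$ uniform modulo $s$. By the Chinese remainder theorem and Lemma~\ref{lem:gradient} at the primes dividing $s$, the probability is $O(s^{\epsilon-\rho/(128d^2)})$. This gives \eqref{eq:goal}.

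In case (c) we remove $\te\cdot\G_{\vm}$ by partial summation, complete the sum modulo $q$, and apply \eqref{eq:katz} at each good prime factor. Since $d-k\geq2$, the linear term introduced by completion does not affect the leading form $H_{\h}=\partial_{\{1,\dotsc,k\}}(\va\cdot\F)$. Thus
\[
\cS(f_{\h})\ll P^\epsilon\prod_{p\mid q,\ p\text{ good}}p^{-(\rk_pH_{\h})/2}.
\]
If $q$ is prime we apply Lemma~\ref{lem:rank} directly. If $q\leq Y$ we first take $\h$ uniform modulo $q$, so that the mean factorises, and apply the lemma to each factor. Either way $\E_{\h}\cS(f_{\h})\ll P^\epsilon Y^{-\rho/8}$.
\end{proof}

\subsection{Denominators with a large prime factor}

Here we use Weyl differencing and the shrinking lemma, in the following form \cite[Lemmas~2.1--2.4]{Birch}. If $f$ is a real polynomial of degree at most $g$, where $2\leq g\leq d$, and $Z=P^\vartheta$ with $0<\vartheta\leq1$ fixed, then
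\begin{equation}\label{eq:weyl}
\cS(f)^{2^{g-1}}\ll P^\epsilon\Pr\nolimits_{|\y_1|,\dotsc,|\y_{g-1}|\leq Z}\bigl(\|\vec\Gamma_f(\y_1,\dotsc,\y_{g-1})\|\leq Z^{g-1}P^{-g}\bigr)
\end{equation}
uniformly in $f$. The vector $\vec\Gamma_f=(\y_1\cdot\nabla)\dotsm(\y_{g-1}\cdot\nabla)\nabla f$ depends only on the degree $g$ part of $f$.

\begin{lemma}\label{lem:rough}
Let $m_1,\dotsc,m_k$ be multipliers with $k\leq d-j(L+1)$, and assume \eqref{eq:rational}. If $q\leq P^L$ has a prime factor $p>T$, and $|\te|\leq(qP)^{-3j}$, then $D(\al;\vm)\ll P^{-\kappa}$.
\end{lemma}

\begin{proof}
Write $q=P^u$, and put $g=\lceil j(u+1)\rceil$ and $Z=P^{1-1/j}$. Then $j\leq g\leq j(L+1)$. By appending multipliers equal to $1$ we may assume that $k=d-g$. Apply \eqref{eq:weyl} to $f_{\h}$, and again write $H_{\h}=\partial_{\{1,\dotsc,k\}}(\va\cdot\F)$. The coefficients of $\partial_{\{1,\dotsc,k\}}(\te\cdot\F)$ are $O(|\te|P)=O(P^{-g})$. So the event in \eqref{eq:weyl} implies
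\[
\|q^{-1}\vec\Gamma_{H_{\h}}(\y_1,\dotsc,\y_{g-1})\|\ll Z^{g-1}P^{-g}=P^{-1-(g-1)/j}\leq(qP)^{-1}.
\]
Hence $\vec\Gamma_{H_{\h}}$ vanishes modulo $q$, and so modulo $p$. Restricting to the diagonal shows that this condition defines a cone of codimension at least $\rk_pH_{\h}$. As $Z<p$, we obtain
\[
\cS(f_{\h})\ll P^\epsilon Z^{-2^{1-g}\rk_pH_{\h}}.
\]
Lemma~\ref{lem:rank} with $s=\rho/j$ now gives
\[
D(\al;\vm)^{2^k}\ll Y^{-\rho/j}+P^\epsilon Z^{-2^{1-g}(1-1/j)\rho}\ll P^{-2^{1-g}(1-2/j)\rho},
\]
since $2^{g-1}\geq2^{j-1}\geq dj$. As $k+g=d$, this is the required bound.
\end{proof}

\section{Choosing the multipliers}

In this section we prove Propositions~\ref{prop:generic} and~\ref{prop:pointwise}. Call a positive integer \emph{smooth} if it has no prime factor exceeding $T$. A smooth integer $m\leq P^L$ is a product of $2L+1$ multipliers, some of which may equal $1$. To see this, merge factors until any two have product greater than $T$, and note that $T^{L+1}\geq P^L$.

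\subsection{Approximation with smooth denominators}

The first lemma is the familiar bilinear approach to Diophantine approximation with smooth numbers; compare Yau \cite{Yau} and Baker \cite{Baker}.

\begin{lemma}\label{lem:mult}
Let $\be,\vec\xi\in\R^r$, $X\geq P$ and $T^k\geq X^{11r}$, with $P$ large in terms of $k$ and $r$. Then either there are multipliers with $\|m_1\dotsm m_k\be-\vec\xi\|\leq1/X$, or there is $\vr\in\Z^r$ with
\[
0<|\vr|\leq X^{7r},\qquad\|\vr\cdot\be\|\leq X^{5r}T^{-k}.
\]
\end{lemma}

\begin{proof}
Suppose that the first alternative fails. Fix a $C^\infty$ function $w$ supported in $[-1,1]^r$ with integral $1$. By Poisson summation,
\[
\sum_{\vr\in\Z^r}\widehat w(\vr/X)\,e(-\vr\cdot\vec\xi)\,\E_{1\leq m_1,\dotsc,m_k\leq T}\,e(m_1\dotsm m_k\,\vr\cdot\be)=0.
\]
The term $\vr=\vec0$ is $1$, and the terms with $|\vr|>X^2$ contribute $o(1)$. So there is $\vr_0$ with $0<|\vr_0|\leq X^2$ such that $\gamma=\vr_0\cdot\be$ satisfies $|\E\,e(m_1\dotsm m_k\gamma)|\gg X^{-2r}$.

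By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\leq T^kX^{-5r}$ and $|q\gamma-a|\leq X^{5r}T^{-k}$. Group the first $\lfloor k/2\rfloor$ variables $m_i$ into one product and the rest into another. We get a bilinear sum with coefficients $O(P^\epsilon)$ and lengths $M_1,M_2\geq X^{5r}$, where $M_1M_2=T^k$. Vinogradov's bound for such sums \cite[Chapter~13]{IK} gives
\[
X^{-2r}\ll P^\epsilon\Bigl(\frac1q+\frac1{M_1}+\frac1{M_2}+\frac q{M_1M_2}\Bigr)^{1/2}\ll P^\epsilon\bigl(q^{-1}+X^{-5r}\bigr)^{1/2}.
\]
Hence $q\leq X^{5r}$, and we take $\vr=q\vr_0$.
\end{proof}

\begin{lemma}\label{lem:approx}
For each $r\geq1$ there is a polynomial $C_r$ with the following property. Let $A,B\geq1$ and $P\leq X\leq P^B$, with $P$ large in terms of $A,B,r$. For every $\be\in\R^r$ there are a positive integer $q$ and a smooth integer $m$ with
\[
qm\leq X^{C_r(A)},\qquad\|qm\be\|\leq(qX)^{-A}.
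\]
\end{lemma}

\begin{proof}
Let $r=1$. Apply Lemma~\ref{lem:mult} with $\xi=0$, with $X^A$ in place of $X$, and with the least $k$ for which $T^k\geq X^{13A^2}$. In the first alternative we take $q=1$. In the second we take $m=1$, and obtain $q\leq X^{7A}$ with $\|q\beta\|\leq X^{-8A^2}\leq(qX)^{-A}$. So $C_1(A)=14A^2$ is admissible.

Now let $r>1$, and put $C=C_{r-1}(A)$ and $A'=(C+1)(A+1)$. The case $r=1$ gives $q_1,m_1$ with $\|q_1m_1\beta_1\|\leq X_1^{-A'}$, where $X_1=q_1X$. Apply the case $r-1$ to $q_1m_1(\beta_2,\dotsc,\beta_r)$ with the parameters $A$ and $X_1$, obtaining $q_2,m_2$ with $q_2m_2\leq X_1^C$. Put $q=q_1q_2$ and $m=m_1m_2$. The last $r-1$ coordinates satisfy the required bound, and
\[
\|qm\beta_1\|\leq X_1^{C-A'}\leq X_1^{-A(C+1)}\leq(q_2X_1)^{-A}=(qX)^{-A}.
\]
We may take $C_r(A)=(C+1)(C_1(A')+1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:generic}}\label{sec:generic}

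\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Apply Lemma~\ref{lem:mult} to $\al$, with $k=d-j$, $X=4P^j$ and $\vec\xi=(\frac12P^{-j},0,\dotsc,0)$. We have $T^k\geq P^{d-j-1}$, so the second alternative would put $\al$ in $\mathfrak{E}$. Hence there are multipliers for which \eqref{eq:rational} holds with $q=1$ and $\frac14P^{-j}\leq|\te|\leq P^{-j}$. Then $\Theta\geq\frac14Y^k\geq Y^{1/2}$, and the result follows from Lemma~\ref{lem:small}(a) and \eqref{eq:monotone}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pointwise}}\label{sec:pointwise}

\begin{proof}[Proof of Proposition~\ref{prop:pointwise}]
The lists of multipliers below have length at most $K+2L+2$. By \eqref{eq:sizes} they are short enough for Lemmas~\ref{lem:small} and~\ref{lem:rough}. We use \eqref{eq:monotone} without comment.

(i) Apply Lemma~\ref{lem:approx} to $Q\al$ with $X=P$ and $A=3j$. We obtain a smooth $m_0$ with
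\[
m_0Q\al=\va/q+\te,\qquad qm_0\leq P^L,\qquad q|\te|\leq(qP)^{-3j}.
\]
These inequalities persist when $\va/q$ is put in lowest terms. If $q$ is not smooth, append to $q_1,\dotsc,q_i$ a list of $2L+1$ multipliers with product $m_0$, and apply Lemma~\ref{lem:rough}.

If $q$ is smooth, put $m=qm_0$. Then $m$ is smooth and $\|mQ\al\|\leq P^{-j}$. Append $2L+1$ multipliers with product $m$, so that $k=i+2L+1$. If \eqref{eq:exceptional} fails then $\|mQ\al\|P^dT^{-k}\geq P^{L-1}\geq Y^{1/2}$, and Lemma~\ref{lem:small}(a) applies.

(ii) By part (i) with $i=0$, we may assume that
\[
\al=\va/q+\te,\qquad(\va,q)=1,\qquad q\leq P^L,\qquad|\te|\leq P^{3L-d}.
\]
In particular $|\te|\leq(qP)^{-3j}$. If $q$ is not smooth we apply Lemma~\ref{lem:rough} with $k=0$. So let $q$ be smooth.

Suppose that $|\te|P^d\geq Y$. Write $q$ as a product of $k=2L+1$ multipliers, and replace each of them by a multiple of itself lying in $(T/2,T]$. The new product $m$ satisfies $m\al\equiv m\te\pmod{\Z^R}$, and
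\[
|m\te|\leq P^{5L+1-d}\leq P^{-j},\qquad|m\te|P^dT^{-k}\geq2^{-k}Y\geq Y^{1/2}.
\]
So Lemma~\ref{lem:small}(a) applies.

Suppose finally that $|\te|P^d<Y$. Since $\al\notin\fM$, we have $q>Y^2$. We claim that $q$ has a divisor $q_0$ which is an admissible denominator in part (b) or (c) of Lemma~\ref{lem:small}. This is clear if $q$ has a prime factor $p\geq Y^{1/2}$. Otherwise write $q=s_1s_2^2$ with $s_1$ squarefree. One of $s_1,s_2$ is at least $Y^{1/2}$. All its prime factors are below $Y^{1/2}$, so it has a divisor in $[Y^{1/2},Y]$. This proves the claim.

Now write $m=q/q_0$ as a product of $2L+1$ multipliers and append a multiplier $1$, so that $k=2L+2$. Then $m\al=\va/q_0+m\te$ and $|m\te|P^dT^{-k}\leq Y/T\leq1$. Part (b) or (c) of Lemma~\ref{lem:small} completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:coset}}\label{sec:coset}

Averaging over $\la$ imposes congruence conditions on $\x$ modulo each $q_\nu$. Differencing along multiples of $q_\nu$ removes the conditions for that prime, and Lemma~\ref{lem:vdc} retains the square root of their density. The conditions not yet removed are doubled at each step. We show that they remain independent, so that every prime yields the same saving.

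\begin{proof}[Proof of Proposition~\ref{prop:coset}]
Let $\chi_\mu(\x)$ be $1$ if $q_\mu\mid\la\cdot\F(\x)$ for all $\la\in\Lambda$, and $0$ otherwise. By orthogonality,
\[
\E_{\la\in\Lambda/Q\Lambda}\,S(\al+\la/Q)=\sum_{\x\in P\cB\cap\Z^n}\chi_1(\x)\dotsm\chi_i(\x)\,e(\al\cdot\F(\x)).
\]
For $0\leq\nu\leq i$ and $\h=(\h_1,\dotsc,\h_\nu)$ define
\begin{gather*}
\chi_\mu^{(\nu)}(\x;\h)=\prod_{J\subset\{1,\dotsc,\nu\}}\chi_\mu\Bigl(\x+\sum_{t\in J}q_t\h_t\Bigr),\\
A_\nu=\E_{\h}\sup_BP^{-n}\Bigl|\sum_{\x\in B\cap\Z^n}e\bigl(\Delta_{q_1\h_1}\dotsm\Delta_{q_\nu\h_\nu}\al\cdot\F(\x)\bigr)\prod_{\nu<\mu\leq i}\chi_\mu^{(\nu)}(\x;\h)\Bigr|,
\end{gather*}
where $B$ runs over boxes in $[-P,P]^n$. We must bound $A_0$, and we know that $A_i=D(\al;q_1,\dotsc,q_i)^{2^i}$.

Let $\nu<i$ and $p=q_{\nu+1}$. The function $\chi_{\nu+1}^{(\nu)}$ is periodic in $\x$ modulo $p$. Apply Lemma~\ref{lem:vdc} with this weight, and then Cauchy's inequality in $\h$. This gives
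\begin{equation}\label{eq:step}
A_\nu^2\ll\pi_\nu A_{\nu+1},\qquad\text{where}\quad\pi_\nu=\E_{\h}\,\E_{\x\bmod p}\,\chi_{\nu+1}^{(\nu)}(\x;\h).
\end{equation}
We claim that
\begin{equation}\label{eq:density}
\pi_\nu\ll p^{-r2^\nu}.
\end{equation}
Since $\Lambda$ is a direct summand of $\Z^R$, the quotient $\Lambda/p\Lambda$ is an $r$-dimensional subspace of $\mathbb{F}_p^R$. By orthogonality, $\chi_{\nu+1}^{(\nu)}(\x;\h)$ is the mean of $e(f(\x)/p)$ over all families $(\la_J)$ of $2^\nu$ vectors in this subspace, where
\[
f(\x)=\sum_J\la_J\cdot\F\Bigl(\x+\sum_{t\in J}q_t\h_t\Bigr)=\sum_I\Bigl(\prod_{t\in I}\Delta_{q_t\h_t}\Bigr)\vb_I\cdot\F(\x),\qquad\vb_I=\sum_{J\supset I}\la_J.
\]
The zero family contributes $p^{-r2^\nu}$ to $\pi_\nu$. For any other family some $\vb_I$ is nonzero, as one sees by taking $I$ maximal with $\la_I\neq\vec0$. Let $l$ be the least size of a set $I$ with $\vb_I\neq\vec0$. Over $\mathbb{F}_p$ the polynomial $f$ has degree at most $d-l$, and its degree $d-l$ part is
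\[
\sum_{|I|=l}\Bigl(\prod_{t\in I}q_t\Bigr)\partial_I(\vb_I\cdot\F).
\]
The primes $q_1,\dotsc,q_\nu$ are units modulo $p$. So \eqref{eq:katz} and Lemma~\ref{lem:rank} give
\[
\E_{\h}\bigl|\E_{\x\bmod p}\,e(f(\x)/p)\bigr|\ll Y^{-\rho/4}\leq P^{-2^{d-4}}\leq p^{-R2^K}.
\]
This proves \eqref{eq:density}. Iterating \eqref{eq:step}, we conclude that
\[
A_0\ll A_i^{1/2^i}\prod_{\nu=0}^{i-1}\pi_\nu^{1/2^{\nu+1}}\ll D(\al;q_1,\dotsc,q_i)\,(q_1\dotsm q_i)^{-r/2}.\qedhere
\]
\end{proof}

\end{document}
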